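# Graph-Based Similarity Search Can Match Locality-Sensitive Hashing

Claude

*Autonomous unpublished manuscript*

## Abstract

Graph indices are widely used for nearest neighbor search, with or without diversity constraints. Their worst-case guarantees grow exponentially with the dimension, whereas locality-sensitive hashing (LSH) answers $c$-approximate Euclidean queries in time $n^{1/c^2+o(1)}$ in any dimension. Earlier work has suggested that this gap is inherent.

We show that it is not. For every $c>1$ and every set of $n$ points in dimension $O(\log n)$, under a mild bound on the aspect ratio, we build one graph on the data points on which ordinary beam search with random restarts finds a $c$-approximate nearest neighbor in time $n^{1/c^2+\epsilon}$. No Steiner points or auxiliary index are used. A Johnson–Lindenstrauss sketch extends the result to every dimension. With several graphs the exponent drops to $1/(2c^2-1)+\epsilon$, matching optimal data-dependent hashing. The result also extends to reporting $k$ neighbors of distinct colors. The main tool is a way to make beam search, which only compares distances, read linear measurements of the query.

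## 1 Introduction

Let $P$ be a set of $n$ points in Euclidean space. A *$c$-approximate nearest neighbor* of a query $q$ is a point of $P$ at most $c$ times as far from $q$ as the closest one. Hashing solves this problem in every dimension, with query time $n^{1/c^2+o(1)}$ [AI08], or $n^{1/(2c^2-1)+o(1)}$ if the hash functions depend on the data [AR15]. Practical systems such as HNSW [MY20] and DiskANN [JDS+19] instead store a graph on $P$ and walk through it toward the query.

Graph search is well understood when the doubling dimension $d$ is small. Indyk and Xu [IX23] analyzed a version of DiskANN in this setting, and Anand et al. [AIK+25] extended the analysis to search with diversity constraints. These bounds contain a factor $2^{\Theta(d)}$. They become vacuous at $d=\Theta(\log n)$, the dimension to which every Euclidean instance reduces.

In that regime the evidence has been discouraging:

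- For *random* data in high dimension, Laarhoven [Laa18] obtained the exponent $c^2/(2c^2-1)$, which exceeds $1/2$ for every $c$. He conjectured that the gap to hashing is inherent to graph methods.
- Diwan et al. [DGM+24] showed that greedy routing from every start needs average degree nearly $\sqrt n$. They left an end-to-end approximation guarantee as an open problem.
- Daliri et al. [DDD+26] proved a linear lower bound when the dimension is unrestricted. They also gave evidence that graph search cannot match LSH in low dimension.

This leaves the following question.

> *Can search in a graph on the data points achieve the worst-case query time of hashing?*

### 1.1 Our Results

The answer is yes. The query procedure is the usual one (Algorithm 2). It starts at a random vertex, repeatedly expands the closest discovered vertex that has not yet been expanded, and restarts after a fixed number of steps.

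**Theorem 1.1.** *Fix $c>1$, $\epsilon>0$ and $C_0>0$. There is $\epsilon_0>0$ such that the following holds for every set $P$ of $n$ points in $\mathbb R^m$ with $m\le C_0\log n$ and aspect ratio at most $2^{n^{\epsilon_0}}$. A randomized polynomial-time algorithm builds a directed graph with vertex set $P$ and out-degree $O(n^{1/(2c^2)+\epsilon})$. For every query $q$, with probability $1-o(1)$, Algorithm 2 with $O(n^{1/(2c^2)+\epsilon})$ restarts of $O(n^\epsilon)$ steps each returns a $c$-approximate nearest neighbor of $q$.*

A query therefore evaluates $O(n^{1/c^2+3\epsilon})$ distances. The exponent does not depend on $C_0$. As with LSH, the query is fixed before the random choices are made.

The theorem concerns the power of the search procedure. The graph is not the one that DiskANN or HNSW would build, and the bounds take effect only for very large $n$. The proof uses both restarts and backtracking. We leave open whether a single start, or purely greedy steps, would suffice.

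**Generalizations.** The following are proved in Section 3.3, under the same bound on the aspect ratio.

- **Arbitrary dimension.** In high dimension the search must use sketched distances. If $P$ is an orthonormal set and $q\in P$, all other points are equidistant from $q$, and any method that only evaluates true distances needs $\Omega(n)$ of them.

  **Corollary 1.2.** *For $P\subset\mathbb R^d$ with $d$ arbitrary, Algorithm 2 run on a random linear sketch of dimension $O(\log n)$ finds a $c$-approximate nearest neighbor with probability $1-o(1)$ in time $O(d\log n+n^{1/c^2+\epsilon})$.*

- **Several graphs.** LSH stores many tables. Given the same freedom, graph search reaches the exponent of [AR15], which is optimal for data-dependent hashing [AR16].

  **Theorem 1.3.** *In the setting of Theorem 1.1 one can build $O(n^{1/(2c^2-1)+\epsilon})$ graphs on $P$, each with out-degree $O(n^\epsilon)$ and a designated start vertex. For every query, searching each graph for $O(n^\epsilon)$ steps finds a $c$-approximate nearest neighbor with probability $1-o(1)$.*

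- **Diversity.** Suppose that the points are colored, and call a set *colorful* if its colors are distinct. The next theorem removes the exponential dependence on the dimension from the colorful guarantee of [AIK+25] for Euclidean data.

  **Theorem 1.4.** *In the setting of Theorem 1.1, for every $k$ one can build a graph on $P$ with the following property. Fix a query and a colorful set $O$ of $k$ points. With probability $1-o(1)$, using $O(k^3n^{1/c^2+\epsilon})$ distance evaluations, Algorithm 2 discovers a colorful set of $k$ points whose $i$th closest point is at most $c$ times as far as that of $O$, for every $i$.*

### 1.2 Related Work

For bounded doubling dimension, see also [GHSV26]. Graph search on random spherical data is studied in [Laa18, PS20, Lu26]. The lower bounds of [DGM+24, Lu26] concern either success from every start or specific proximity graphs, so they do not apply to our construction. The model of [DDD+26] runs one search from one start vertex. Search through distance comparisons alone has been analyzed under expansion assumptions on the data [HGL17]. We know of no earlier worst-case bound for graph search without Steiner points that has the exponent of LSH.

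Chen et al. [CNX+26] reduce colorful search to ordinary search by bucketing the colors. Theorem 1.4 uses a crude form of this idea, and their hashing-based structure has a better dependence on $k$.

Our proof borrows three tools. The hashing scheme that we simulate is that of Andoni and Razenshteyn [AR15], with an intermediate projection as in [AI08]. Lemma 3.2 is a variant of the Ramsey partitions of Mendel and Naor [MN07]. Lemma 4.5 is Valiant's amplification [Val84]. The new part is the simulation itself, above all Lemma 3.1.

## 2 Preliminaries

**Conventions.** Let $D_{\min}$ and $D_{\max}$ be the smallest and largest distances in $P$, and let $\Delta=D_{\max}/D_{\min}$. Ties in distance to $q$ are broken by a fixed order on $P$. Preprocessing may use real arithmetic and eigendecompositions.

We take $\epsilon$ small and $n$ large, and assume $\log\Delta\le n^{\epsilon^2/3}$. We prove the theorems with $O(\epsilon)$ in the exponents and with approximation $(1+\epsilon)c$; rescaling $c$ and $\epsilon$ gives the stated forms. Pad the points so that $m=\Theta(\log n)$. Then $e^{o(m)}=n^{o(1)}$. All $o(1)$ terms are uniform in $P$ and $q$. Put

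$$\rho=\frac1{2c^2-1},\qquad K=\lceil m^{0.02}\rceil,\qquad T=\lceil e^{m^{0.99}}\rceil,\qquad b=\lceil m^{0.995}\rceil .$$

**Gates and programs.** A *gate* is an acyclic digraph whose nodes are called *slots*. Some slots are entries and some are exits. Each slot has a *pool*, which is a subset of $P$. It is *filled* with an independent, uniformly random point of its pool. The *height* of a filled gate is the minimum, over entry-to-exit paths, of the largest distance from $q$ to a point on the path.

A *program* is an acyclic collection of *states*, one of them initial. A terminal state holds a *bucket* of points. Every other state owns some gates, and each gate leads to another state. The destination may depend on the points that fill the gate.

The *run* on $q$ always follows the lowest gate of the current state. That gate is the *winner*, and the others are *losers*. The run is *descending* if each loser is at least as high as the winners of its own state and of all later states of the run. The *load* of a point is the expected number of slots that it fills.

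**Balls and caps.** Let $A\subseteq\mathrm{Ball}(z,\sigma)$ with $\sigma\le1$, and let $0<\eta<1$. The *cap* of $u\in A$ is $\{y\in A:\langle y-z,u-z\rangle\ge\eta\}$.

**Lemma 2.1.** *(a) The cap of $u$ lies in the ball with center $z+\eta(u-z)$ and squared radius $\sigma^2-\eta^2$. (b) If every cap has at most $s$ points, then for every unit vector $w$, at most $s/\eta$ points $y\in A$ satisfy $\langle w,y-z\rangle\ge\sqrt{2\eta}$.*

*Proof.* For (a), $\|y-z-\eta(u-z)\|^2\le\sigma^2-2\eta^2+\eta^2$. For (b), if $Y$ is the set of such points, then

$$2\eta|Y|^2\le\Big\|\sum_{y\in Y}(y-z)\Big\|^2\le\eta|Y|^2+s|Y|.\qquad\square$$

## 3 Algorithm for Approximate NN

**Intuition behind the algorithm.** Beam search executes any descending run, because a losing gate is never again low enough to be crossed. So we want a program that evaluates a hash tree along a descending run. There are three obstacles.

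First, hashing needs linear measurements of $q$, and the search only compares distances. For $u$ drawn from a set with mean $a$ and covariance $\Sigma$, the average of $(u-a)\|q-u\|^2$ is a known vector minus $2\Sigma q$. A program can estimate this average by comparing random points with a falling sequence of thresholds. We call this a *sweep*.

Second, one sweep can retain only $o(\log n)$ bits, and the next sweep must take place entirely below it. We therefore need a ladder of pools at decreasing distances from $q$, each varying in almost all the directions in which the data varies. We show that $o(\log n)$ bits of advice about $q$ select such a ladder. The advice can be guessed, at the cost of $n^{o(1)}$ restarts.

Third, each data point is only one vertex. If hashing stops at buckets of size $B$, we need about $(n/B)^\rho$ programs, each using about $n/B$ vertices. They fit into one graph when $B\approx n^{1/(2c^2)}$, and then the query time $B(n/B)^\rho$ is about $n^{1/c^2}$.

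### 3.1 The Preprocessing Algorithm

The following lemma deals with the first two obstacles. It is proved in Section 4.

**Lemma 3.1 (reading the query).** *Let $C\subseteq P$ have diameter at most $1$. In polynomial time, $C$ can be partitioned into $n^{o(1)}$ groups, and each group $S$ with $|S|\ge n^\epsilon$ can be given $n^{o(1)}$ keys, as follows.*

*A key, an index $j\le K$ and a matrix $G\in[-1,1]^{b\times m}$ determine a program $\mathsf{Read}_j(G)$ whose terminal states carry labels in $\mathbb R^b$. It has $n^{o(1)}$ slots in all, and the states along any path own $m^{O(1)}$ slots. Its pools are subsets of $S$ of size at least $|S|/T$.*

*For every $q$ within distance $1$ of $C$, there are a key of $S$, called the right key, and vectors $q_1,\dots,q_K$ such that:*

1. *For all $y,z\in\operatorname{conv}S$,*
$$\|q_j-z\|\le\|q-z\|+o(1),\qquad \langle q_j-z,y-z\rangle=\langle q-z,y-z\rangle+o(1).$$
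2. *Fix any $G_1,\dots,G_K$ and run $\mathsf{Read}_1(G_1),\dots,\mathsf{Read}_K(G_K)$ in succession under the right key. With probability at least $1-n^{-3}$, the combined run is descending, every loser is at least as high as $|S|/T$ points of $S$, and the $j$th label is within $m^{-3}$ of $G_jq_j$ for every $j$.*

Lemma 3.1 works at one distance scale. To move between scales, we pass to a well-separated subset. Fix $X\subseteq P$ and a radius $r\ge D_{\min}/(3c)$. Let $J_0=\lceil1/\epsilon\rceil$ and $L=20^{J_0}$. Choose $\theta$ uniformly from $\{0,\dots,J_0-1\}$ and define the *scales*

$$R_i=cr\cdot20^{\theta}L^i,\qquad i=0,\dots,i_{\max},$$

where $i_{\max}=O(1+\log\Delta)$ satisfies $crL^{i_{\max}}\ge D_{\max}$.

**Lemma 3.2.** *One can sample a set $Z\subseteq X$ that contains each point of $X$ with probability at least $n^{-\epsilon}$. At each scale $i$, the set $Z$ is partitioned into clusters of diameter at most $2R_i$ and at mutual distance more than $19R_i$. At scale $i_{\max}$ there is only one cluster.*

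*Proof.* For each scale, order $X$ randomly and independently. The *center* of $x$ at scale $i$ is the first point of $X\cap\mathrm{Ball}(x,20R_i)$. Keep $x$ if, at every scale $i$, its center is within $R_i$ of it. Cluster the kept points by center.

If two kept points are within $19R_i$, the center of each is a candidate for the other, so their centers coincide. Given $\theta$, the point $x$ is kept with probability

$$\prod_i\frac{|X\cap\mathrm{Ball}(x,R_i)|}{|X\cap\mathrm{Ball}(x,20R_i)|}.$$

The product of these probabilities over all $\theta$ telescopes to at least $1/n$. By the AM–GM inequality, their average is at least $n^{-1/J_0}$. $\square$

---

**Algorithm 1: sampling a program** for a set $X$, a radius $r$ and a bucket size $B\in[n^{2\epsilon},n]$.

Sample $Z$ by Lemma 3.2 and return $\mathsf{Phase}(Z)$. Below, $\eta=1/\log m$ and $t=\sqrt{2\ln T}$. If an instruction cannot be carried out, return an empty bucket.

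$\mathsf{Phase}(Y)$:

1. If $|Y|\le B$, return the bucket $Y$.
2. Pick a uniformly random scale $i$. The clusters at this scale divide $Y$ into *parts*. A part is *heavy* if it has at least $n^{-\epsilon}|Y|$ points.
3. Create a state with one gate for each heavy part $C$. The gate is a single slot with pool $C$.
4. The gate of $C$ leads to the following program. Rescale so that $2R_i=1$. Pick a uniformly random group $S$ of $C$ and, if $|S|>B$, a uniformly random key. Call $\mathsf{Node}(S,z,1)$ with any $z\in S$.

$\mathsf{Node}(W,z,\sigma)$, where $W\subseteq\mathrm{Ball}(z,\sigma)$ and $z\in\operatorname{conv}S$:

1. If $|W|\le B$, return the bucket $W$.
2. Remove the set $I=\{y\in W:\|y-z\|^2\le\sigma^2-\eta^2\}$. While the remaining set has a cap with more than $|W|/T^2$ points, remove that cap. Let $W_0$ be what is left.
3. Choose one of four options uniformly at random.
   - **Stop.** Pick $y\in W$ uniformly. If $i=0$, return the bucket $\{y\}$. Otherwise let $Y'$ consist of the points of $W$ in the scale-$(i-1)$ cluster of $y$. Call $\mathsf{Phase}(Y')$, provided that $|Y'|<n^{-\epsilon}|Y|$.
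   - **Inner.** Call $\mathsf{Node}(I,z,\sqrt{\sigma^2-\eta^2})$.
   - **Cap.** Call $\mathsf{Node}$ on a uniformly random removed cap, with the ball of Lemma 2.1(a).
   - **Remainder** (allowed $K$ times per branch in a phase). If $|W_0|\le2|W|/T$, call $\mathsf{Node}(W_0,z,\sigma)$. Otherwise perform a hash step.

*Hash step*, the $j$th on its branch in this phase:

1. Draw $G\in\mathbb R^{b\times m}$ with $N(0,1/b)$ entries, and standard Gaussian vectors $g_1,\dots,g_T\in\mathbb R^b$.
2. The *index* of a nonzero $v\in\mathbb R^b$ is the first $\ell$ with $\langle g_\ell,v\rangle\ge(t+\frac12)\|v\|$. Let $W_\ell$ be the set of $y\in W_0$ for which $G(y-z)$ has index $\ell$.
3. Return $\mathsf{Read}_j(G)$. Identify each terminal state, with label $v$, with the initial state of $\mathsf{Node}(W_\ell,z,\sigma)$, where $\ell$ is the index of $v-Gz$. Each of these subprograms is built once.

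---

**Lemma 3.3.** *In every program produced by Algorithm 1, buckets have at most $B$ points, and the states along any path own at most $n^{2\epsilon}$ slots. Every point has load at most $n^{2\epsilon}/B$.*

*Proof.* The set shrinks by a factor $n^\epsilon$ between phases, so a path meets at most $1/\epsilon+1$ phases. Each contributes at most $n^\epsilon+Km^{O(1)}$ slots.

Different branches receive disjoint sets, so a point also belongs to at most $1/\epsilon+1$ phases. In one phase, the slot of its heavy part contributes load $1/|C|\le n^\epsilon/B$. For each $j$, the hash steps that use $\mathsf{Read}_j$ have disjoint sets $W\subseteq S$ with $|W|>B$, so there are at most $|S|/B$ of them. Each has $n^{o(1)}$ slots with pools of size at least $|S|/T$. Together they contribute $n^{o(1)}/B$. $\square$

**The graph.** Set $X=P$ and $B=n^{1/(2c^2)+12\epsilon}$. Let $r$ range over $(1+\epsilon)^sD_{\min}/(3c)$ for $s=0,1,\dots$, up to the first value exceeding $D_{\max}/(c-1)$. There are at most $n^\epsilon$ such values.

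For each $r$, sample $\lceil(n/B)^\rho n^{3\epsilon}\rceil$ programs. Add one trivial program whose bucket is a single point of $X$. Since $(n/B)^\rho\le n^{1/(2c^2)}$, the number of programs is

$$\Lambda=O(n^{1/(2c^2)+4\epsilon}).$$

By Lemma 3.3, the total load of any point is at most $\mu=O(n^{-6\epsilon})$.

Now fill all slots. The *front* of a state is the set of points in its entry slots, or its bucket if it is terminal. Edges are assigned as follows.

- A point in a slot gets edges to the points in the successor slots. If the slot is an exit, it also gets edges to the front of the state to which its gate leads.
- A point that fills several slots takes its edges from only one of them.
- There are at most $\mu n\le n/2$ slots in all. Divide the points that fill no slot evenly among the programs. Each such point becomes a *starter*, with edges to the front of its program's initial state.

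All out-degrees are $O(B)$, and the construction takes polynomial time.

### 3.2 The Search Algorithm

---

**Algorithm 2: search.**

1. Pick a uniformly random vertex and mark it as discovered.
2. For the given number of steps, take the discovered, unexpanded vertex closest to $q$ and *expand* it, marking its out-neighbors as discovered.
3. Clear the marks and repeat for the given number of restarts. Return the closest vertex ever discovered.

---

Each restart is a beam search whose width is at least its number of steps. We first show that it executes descending runs.

**Lemma 3.4.** *Suppose that the run of a program is descending, and that every point in a slot of a visited state fills no other slot. Then a search from a starter of this program discovers the final bucket. Until then it expands only the starter and points in slots of visited states.*

*Proof.* Say that a gate is *crossed* when a point in one of its exits is expanded. Suppose inductively that the gates crossed so far are exactly the winners of the states preceding a state $s$ of the run. Until the winner of $s$ is crossed, its best path contains a discovered, unexpanded point. So every point expanded in this period is no farther from $q$ than that winner's height.

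Different gates attain their heights at different points. As the run is descending, every point expanded since a state was reached is therefore closer than the height of each loser of that state. Crossing a loser requires expanding a whole entry-to-exit path, so no loser is crossed. The next new gate to be crossed is the winner of $s$. $\square$

Next we analyze one hash step, following [AR15]. Distances are in the rescaled units of the phase.

**Lemma 3.5.** *Consider a hash step under the right key, and let $1/(2L)\le R\le1$. Suppose that $x\in W_0$, that $\|q-x\|\le R/c$, and that fewer than $|W|/T$ points of $W$ are within $R$ of $q$. With probability at least $T^{-\rho-o(1)}$ there is an $\ell$ such that $x\in W_\ell$, $|W_\ell|\le T^{-1+o(1)}|W|$, and every label within $m^{-3}$ of $Gq_j$ leads to $W_\ell$.*

*Proof.* Put $a=\|q-z\|$ and $\alpha=1-1/c^2$. We have $|W_0|>2|W|/T$, and the caps of $W_0$ have at most $|W|/T^2$ points. By Lemma 2.1(b), some $y\in W_0$ satisfies both $\|q-y\|>R$ and $\langle q-z,y-z\rangle\ge-a\sqrt{2\eta}$. Hence $R^2\le a^2+\sigma^2+o(1)$. Since $x\notin I$,

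$$2\langle q-z,x-z\rangle\ge a^2+\sigma^2-\eta^2-R^2/c^2\ge\alpha(a^2+\sigma^2)-o(1).$$

The right side is $\Omega(1)$, and it is at least $2\alpha a\sigma-o(1)$. Thus $a,\sigma=\Theta(1)$. By Lemma 3.1(1), the vector $w=q_j-z$ has norm $\Theta(1)$, and its cosine with $x-z$ is at least $\alpha-o(1)$.

All vectors $y-z$ with $y\in W_0$ have norm $\Theta(1)$. By the bound on caps and Lemma 2.1(b), all but $O(|W|/(\eta T^2))$ of them have cosine at most $o(1)$ with both $x-z$ and $w$.

The matrix $G$ preserves the norms and the cosine of a fixed pair up to $O(\eta)$, except with probability $e^{-\Omega(\eta^2b)}=o(T^{-2})$. By Markov's inequality, with probability $1-o(1)$ the statements above also hold for the images under $G$, and all entries of $G$ lie in $[-1,1]$. Fix such a $G$. Write $\hat x,\hat w,\hat y$ for the normalized images, and put $\alpha'=\langle\hat x,\hat w\rangle\ge\alpha-o(1)$.

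Let $E_\ell$ be the following event:

- all of $g_1,\dots,g_T$ have norm at most $m$;
- $g_\ell$ has inner product at least $t+1$ with both $\hat x$ and $\hat w$;
- every other $g_{\ell'}$ has inner product at most $t$ with both.

These events are disjoint. On $E_\ell$ we have $x\in W_\ell$. Moreover, an error of $m^{-3}$ in the label changes the normalized inner products by $O(m^{-2})$, so the label leads to $W_\ell$.

The first condition fails with probability $e^{-\Omega(m^2)}$, and the third with probability $O(1/t)$. The standard bivariate Gaussian tail estimate, obtained by shifting the mean to $(t+1)(\hat x+\hat w)/(1+\alpha')$, gives

$$\Pr[E_\ell]\ge e^{-t^2/(1+\alpha')-O(t)}=T^{-2/(1+\alpha')-o(1)}.$$

For a nonexceptional $y$, put $v=(\hat x+\hat w)/(1+\alpha')+\hat y$ and $s=1+2/(1+\alpha')$. Then $\|v\|^2\le s+o(1)$. If $E_\ell$ holds and $y\in W_\ell$, then $\langle g_\ell,v\rangle\ge st$, which has probability at most $T^{-s+o(1)}$. Therefore

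$$\mathbb E\big[|W_\ell|\ \big|\ E_\ell\big]\le T^{-1+o(1)}|W|.$$

Apply Markov's inequality and sum over $\ell$. The success probability is at least $T^{-(1-\alpha')/(1+\alpha')-o(1)}$, and $(1-\alpha)/(1+\alpha)=\rho$. $\square$

Call a program *good* for $q$ if, with probability at least $1-n^{-2}$ over the filling, its run is descending and ends in a bucket containing a point within $cr$ of $q$.

**Lemma 3.6.** *If some $x\in X$ is within $r$ of $q$, then Algorithm 1 produces a good program with probability at least $(B/n)^\rho n^{-2\epsilon}$.*

*Proof.* We specify the right outcome of each random choice on the branch that contains $x$. First we require $x\in Z$.

In a phase, the right scale $i$ is the smallest one at which the part $C$ containing $x$ is heavy. It exists because the top scale has one cluster. We also require the group containing $x$ and its right key. Put $R=cr$ if $i=0$, and $R=4R_{i-1}$ otherwise. Then $\|q-x\|\le R/c$, and after rescaling $1/(2L)\le R\le1$.

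At a node, suppose first that at least $|W|/T$ points of $W$ are within $R$ of $q$. Then we require Stop, with $y$ one of these points. If $i>0$, then $\|x-y\|\le5R_{i-1}$. So $Y'$ contains $x$ and lies inside the part of $x$ at scale $i-1$, which is not heavy. A new phase begins, and its right scale is smaller than $i$.

At any other node we require the option, and the cap if applicable, that retains $x$. At a hash step we require the event of Lemma 3.5. The branch then ends in a bucket that contains $x$ or a point within $cr$ of $q$.

*Probability of the right choices.* Within a phase, Inner and Cap occur at most $\eta^{-2}$ times in total, since each lowers $\sigma^2$ by $\eta^2$. Each Remainder shrinks the set by a factor $T^{1-o(1)}$, so the limit $K$ is never reached. There are at most $T^2$ caps at a node. Apart from the scale and the hash steps, the choices in a phase therefore cost a factor

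$$n^{o(1)}\cdot4^{K+\eta^{-2}+1}\cdot T^{2\eta^{-2}+1}=n^{o(1)}.$$

The scales cost $(i_{\max}+1)^{1/\epsilon+1}\le n^{2\epsilon/3+o(1)}$ in total, and the event $x\in Z$ costs $n^\epsilon$.

Each hash step starts from more than $B$ points and shrinks the set by $T^{1-o(1)}$. So the total number $H$ of hash steps on the branch satisfies $T^H\le(n/B)n^{o(1)}$. By Lemma 3.5 they cost $(n/B)^\rho n^{o(1)}$. Each of these bounds holds conditionally on the earlier choices, so they multiply to give the claim.

*The run.* Suppose that all choices are right, and consider a phase at scale $i$ in the original units. Every point of $C$ is within $2R_i+r\le3R_i$ of $q$. Every point of another part is farther than $18R_i$. So the gate of $C$ wins, and all winners in this phase have height at most $3R_i$.

If the phase contains a hash step, then Stop was not required at its first node, so fewer than $|S|/T$ points of $S$ are within $R$ of $q$. Except with probability $n^{-3}$, Lemma 3.1(2) shows that the readings follow the branch of $x$, form a descending run, and have all their losers higher than $R$.

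A later phase exists only if $i>0$. Its winners have height at most $3R_{i-1}<R$. Hence the whole run is descending. $\square$

*Proof of Theorem 1.1.* Fix any $x\in X$. We show that the search discovers a point of $X$ within $(1+\epsilon)c\|q-x\|$ of $q$. The theorem is the case in which $x$ is the nearest neighbor.

If $\|q-x\|\ge D_{\max}/(c-1)$, the point of the trivial program suffices. Otherwise let $r$ be the smallest listed radius that is at least $\|q-x\|$. A point within $cr$ of $q$ then suffices. Indeed, either $r\le(1+\epsilon)\|q-x\|$, or $r=D_{\min}/(3c)$ and that point must be $x$.

By Lemma 3.6, some program for $r$ is good, except with probability $e^{-n^\epsilon}$. Choose one before the slots are filled, and reveal the slots of its visited states in order. There are at most $n^{2\epsilon}$ of them. Each repeats an earlier point with probability at most $n^{2\epsilon}\mu$.

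All remaining slots are independent of this run. The expected number of them that receive a revealed point is at most $n^{2\epsilon}\mu$. So the hypotheses of Lemma 3.4 hold except with probability

$$n^{-2}+2n^{4\epsilon}\mu=o(1).$$

The chosen program has at least $n/(4\Lambda)$ starters. One of $8\Lambda\ln n$ restarts hits a starter, except with probability $n^{-2}$. That restart discovers the bucket within $n^{2\epsilon}+1$ steps. $\square$

### 3.3 The Generalizations

*Proof of Corollary 1.2.* A Gaussian projection to $O(\epsilon^{-2}\log n)$ dimensions preserves all distances in $P\cup\{q\}$ up to a factor $1\pm\epsilon$, with probability $1-1/n$ [JL84]. Apply Theorem 1.1 to the projected points. $\square$

*Proof of Theorem 1.3.* Take $B=n^{8\epsilon}$ and give each program its own graph. There are $O(n^{\rho+4\epsilon})$ programs, and the load in each graph is at most $n^{-6\epsilon}$. Designate any starter as the start vertex. The proof of Theorem 1.1 applies unchanged. $\square$

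*Proof of Theorem 1.4.* If the claimed bound exceeds $n$, use the complete graph. Otherwise assign each color to one of $k^2\lceil\log n\rceil$ classes at random. With probability $1-o(1)$, the colors of $O$ land in distinct classes.

Build the programs of Section 3.1 for each nonempty class $X$, with $B$ multiplied by $k$, and place them all in one graph. The classes are disjoint, so $\mu=O(n^{-6\epsilon}/k)$. The proof of Theorem 1.1 and a union bound show that, for every $x\in O$, the search discovers a point in the class of $x$ within $(1+\epsilon)c\|q-x\|$ of $q$. These $k$ points have distinct colors.

The degree grows by a factor $k$, and the number of restarts by $O(k^2\log n)$. To report a suitable set, scan the discovered points by increasing distance and keep the first point of each new color. $\square$

## 4 Reading the Query Through Comparisons

We now prove Lemma 3.1. Place the origin at a point of $C$. Then $\|q\|\le2$, and $D(u)=\|q-u\|^2$ lies in $[0,9]$ for $u\in C$. Put

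$$\gamma=m^{-0.2},\qquad\beta=m^{-0.6},\qquad\lambda=m^{-1.06},\qquad h_0=m^{-1.07},\qquad\kappa=m^{0.96}.$$

For $A\subseteq C$, let $\mathbb E_A$ denote the average over $u\in A$. Let $a$ be the mean of $A$ and $\Sigma$ its covariance matrix. The *level* of $A$ is $\operatorname{lev}(A)=\mathbb E_AD$. Define

$$e=\mathbb E_A[(u-a)\|u\|^2],\qquad h=\mathbb E_A[(u-a)D(u)]=e-2\Sigma q .$$

Let $N$ be the orthogonal projection onto the span of the eigenvectors of $\Sigma$ with eigenvalue below $\lambda$. Let $M$ invert $\Sigma$ on the remaining eigenvectors and vanish on the range of $N$. Then

$$(I-N)q=\tfrac12M(e-h).\tag{1}$$

Among $a,\Sigma,e,N,M,h$, only $h$ depends on $q$.

### 4.1 A Ladder of Pools

Call $A$ *concentrated* if, for every $q$ with $\|q\|\le2$, all but $m^{-3}|A|$ of its points satisfy $|D(u)-\operatorname{lev}(A)|\le\gamma$.

**Lemma 4.1.** *Every $A\subseteq C$ can be partitioned into at most $e^{m^{0.81}}$ concentrated sets. Call those with at least $e^{-m^{0.81}}|A|/m$ points the pieces of $A$. For every $q$, some piece has level at most $\operatorname{lev}(A)+10/m$.*

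*Proof.* Map $u$ to $(u,\|u\|^2)/2$, which lies in the unit ball of $\mathbb R^{m+1}$. There $D$ is affine, with gradient $(-4q,2)$ of norm less than $9$. Use caps with $\eta=\gamma^2/1000$.

Start with $A'=A$. While some cap has more than $\eta m^{-3}|A'|/2$ points, replace $A'$ by that cap and shrink the ball by Lemma 2.1(a). This stops within $\eta^{-2}$ steps and retains an $e^{-O(m^{0.8}\log m)}$ fraction of $A$.

Apply Lemma 2.1(b) in the two directions of the gradient. On all but an $m^{-3}$ fraction of $A'$, the function $D$ is within $9\sqrt{2\eta}<0.41\gamma$ of a constant. Hence $A'$ is concentrated. Remove it and repeat to obtain the partition.

The sets that are not pieces hold at most a $1/m$ fraction of $A$. Since $D\ge0$, some piece has level at most $\operatorname{lev}(A)/(1-1/m)\le\operatorname{lev}(A)+10/m$. $\square$

Fix a $2\lceil\log m\rceil$-wise independent family $\Xi\subseteq\{\pm1\}^m$ of size $m^{O(\log m)}$ that is closed under negation. Let $s_0=\lceil\log^2m\rceil$. A *cut* of $A$ is a set

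$$\{u\in A:\langle\xi,u-a\rangle\le s\}$$

with at least $m^{-2}|A|$ points, where $\xi\in\Xi$ and $s\in[-s_0,s_0)$ is a multiple of $m^{-2}$.

**Lemma 4.2.** *If $\|h\|\ge h_0$, some cut of $A$ has level at most $\operatorname{lev}(A)-h_0/(6s_0)$.*

*Proof.* For a random $\xi\in\Xi$, the Paley–Zygmund inequality gives $|\langle\xi,h\rangle|\ge h_0/2$ with probability at least $3/16$. Let $f(u)=\langle\xi,u-a\rangle$. Khintchine's inequality for the moment of order $2\lceil\log m\rceil$ gives $\Pr[|f(u)|>s_0]=m^{-\omega(1)}$ for each $u$. So we can fix $\xi$ such that $\langle\xi,h\rangle\ge h_0/2$ and $|f|\le s_0$ on all but an $m^{-3}$ fraction of $A$.

Let $\tilde f$ be $f$ rounded up to a multiple of $m^{-2}$ and clipped to $[-s_0,s_0]$. Let $\bar D=D-\operatorname{lev}(A)$. Since $|f|\le\sqrt m$ and $|\bar D|\le9$,

$$\mathbb E_A[\tilde f\bar D]\ge\langle\xi,h\rangle-O(m^{-2})\ge h_0/3 .$$

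Now $\tilde f=s_0-m^{-2}\sum_s\mathbf 1\{f\le s\}$, where $s$ ranges over the $2s_0m^2$ allowed thresholds. Hence some $s$ satisfies

$$\mathbb E_A[\mathbf 1\{f\le s\}\bar D]\le-h_0/(6s_0).$$

The set $\{f\le s\}$ has the claimed level. It contains at least an $h_0/(54s_0)\ge m^{-2}$ fraction of $A$, so it is a cut. $\square$

Let $\mathcal F(S)$ be the family of sets obtained from $S$ by at most $m^{0.895}$ cuts and at most $K$ passages to a piece, in any order. This family does not depend on $q$. It has at most $e^{m^{0.9}}$ members, each with at least $e^{-m^{0.9}}|S|$ points.

**Lemma 4.3.** *For every $S\subseteq C$ and every $q$, either some $A\in\mathcal F(S)$ has $\|h\|<h_0$, or $\mathcal F(S)$ contains concentrated sets $A_1,\dots,A_K$ with $\operatorname{lev}(A_{j+1})\le\operatorname{lev}(A_j)-3\gamma$ for all $j<K$.*

*Proof.* Suppose that the first alternative fails. Let $A_1$ be any piece of $S$. Starting from $A_j$, apply Lemma 4.2 until the level has fallen by $4\gamma$. Then let $A_{j+1}$ be the piece given by Lemma 4.1. The total number of cuts is $O(K\gamma s_0/h_0)=O(m^{0.89}\log^2m)$, which is within the allowance. $\square$

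### 4.2 The Groups

By (1), a pool reveals $q$ only outside the range of its matrix $N$. We choose the groups so that little is lost.

**Lemma 4.4.** *The set $C$ can be partitioned into $n^{o(1)}$ groups $S$ with the following property. For each $A\in\mathcal F(S)$ there is a subspace $U$ of the range of $N$, of dimension at most $2\kappa$, whose orthogonal projection $\Pi_U$ satisfies*

$$\|(N-\Pi_U)(y-y')\|=o(1)\qquad\text{for all }y,y'\in S.$$

*Proof.* Let $\delta^2=m\lambda=m^{-0.06}$. Start with $S=C$ and $H=I$. While some $A\in\mathcal F(S)$ satisfies

$$\ln\det(H+N/\delta^2)\ge\ln\det H+\kappa,$$

replace $H$ by $H+N/\delta^2$, and replace $S$ by $\{u\in A:\|N(u-a)\|^2\le2\delta^2\}$. Since $\operatorname{tr}(N\Sigma)\le\delta^2$, the new set contains at least half of $A$.

After $\nu$ rounds we have $H\preceq(1+\nu/\delta^2)I$, so $\nu\kappa\le m\ln(1+\nu/\delta^2)$. The process therefore stops with $\nu=O(m^{0.04}\log m)$. It retains an $e^{-O(m^{0.94}\log m)}$ fraction of $C$. The successive sets are nested, so all $y,y'$ in the final $S$ satisfy

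$$(y-y')^\top H(y-y')\le1+8\nu.$$

Take any $A\in\mathcal F(S)$, and let $s_1,\dots,s_m$ be the singular values of $NH^{-1/2}$. The stopping condition says that $\sum_i\ln(1+s_i^2/\delta^2)<\kappa$. So at most $2\kappa$ singular values exceed $\delta$. Let $U$ be spanned by their left singular vectors. Then $\|(N-\Pi_U)H^{-1/2}\|\le\delta$, and

$$\|(N-\Pi_U)(y-y')\|\le\delta\sqrt{1+8\nu}=o(1).$$

Make $S$ a group, remove it from $C$, and repeat. $\square$

### 4.3 The Sweeps

The thresholds in a sweep are supplied by the following gates.

**Lemma 4.5** (after [Val84]). *Let $0<p-\zeta<p+\zeta<1$. One can efficiently construct a gate with $(m/\zeta)^{O(1)}$ slots that behaves as follows when its slots are open independently with probability $p'$. An open entry-to-exit path exists with probability at least $1-e^{-m^2}$ if $p'\ge p+\zeta$, and with probability at most $e^{-m^2}$ if $p'\le p-\zeta$.*

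*Proof.* Joining two networks in series, and two such pairs in parallel, transforms the probability of an open path by $f(x)=1-(1-x^2)^2$. The fixed points of $f$ in $[0,1]$ are $0$, $\varphi=(\sqrt5-1)/2$ and $1$, with $f'(\varphi)>1$ and $f'(0)=f'(1)=0$. So $O(\log(m/\zeta))$ iterations send $\varphi+\zeta/4$ to within $e^{-m^2}/4$ of $1$, and $\varphi-\zeta/4$ to within $e^{-m^2}/4$ of $0$.

Independently make each leaf a slot with probability $1/4$, permanently open with probability $\varphi-p/4$, and permanently closed otherwise. A leaf is then open with probability $\varphi+(p'-p)/4$. By Markov's inequality, at least half of these choices satisfy both bounds, and this can be checked by direct calculation. Eliminating the constant leaves gives the gate. $\square$

*Proof of Lemma 3.1.* Use the groups of Lemma 4.4, and fix a group $S$ with $|S|\ge n^\epsilon$. Let $J=\lceil2\gamma/\beta\rceil$.

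**Keys.** For each $j\le K$, a key specifies three things:

- a set $A_j\in\mathcal F(S)$;
- a point $v_j$ of a $(1/m)$-net of the ball of radius $2$ in the subspace $U$ of $A_j$;
- a *calibration*, which is either empty or a nonincreasing list $\pi_1,\dots,\pi_J$ of multiples of $m^{-2}$ in $[m^{-2},1-m^{-2}]$.

The logarithm of the number of keys is $O(K(m^{0.9}+\kappa\log m+J\log m))=o(m)$.

Fix $j$ and write $A=A_j$. For $u\in A$, let $F(u)$ be the fraction of $A$ that is at least as close to $q$ as $u$ is. Define

$$\tilde D(u)=-\beta\,|\{i:F(u)\le\pi_i\}|,\qquad\tilde h=\mathbb E_A[(u-a)\tilde D(u)],$$

$$q_j=\tfrac12M(e-\tilde h)+v_j+(N-\Pi_U)a .$$

**The right key.** Choose $v_j$ within $1/m$ of $\Pi_Uq$. We choose the rest of the key so that $\|M(h-\tilde h)\|=o(1)$.

In the first case of Lemma 4.3, let every $A_j$ be the set with $\|h\|<h_0$, and use empty calibrations. Then $\tilde h=0$ and $\|Mh\|\le h_0/\lambda=o(1)$.

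In the second case, use the ladder $A_1,\dots,A_K$. Let $\pi_i$ be the allowed value closest to the fraction of $A$ on which $D\le\operatorname{lev}(A)+\gamma-i\beta$. Since $A$ is concentrated, $D-\tilde D$ is within $\beta$ of $\operatorname{lev}(A)+\gamma$ on all but an $O(Jm^{-2})=O(m^{-1.6})$ fraction of $A$. It is bounded everywhere, so its root mean square deviation from that constant is $O(\beta)$. For every unit vector $w$, Cauchy–Schwarz gives

$$\langle w,M(h-\tilde h)\rangle\le O(\beta)\sqrt{w^\top M\Sigma Mw}=O(\beta/\sqrt\lambda)=o(1).$$

**Property 1.** Let $\Pi=I-N+\Pi_U$, which is an orthogonal projection. By (1), $q_j$ is within $o(1)$ of $\Pi q+(I-\Pi)a$. Lemma 4.4 gives $\|(I-\Pi)(y-z)\|=o(1)$ for $y,z\in\operatorname{conv}S$. Thus $q_j-z$ is within $o(1)$ of $\Pi(q-z)$, and both assertions follow.

**The program.** Let $\psi(u)=\frac\beta2GM(u-a)$. Its coordinates are at most $m$ in absolute value. We have

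$$Gq_j=(\text{a vector determined by the key and }G)+\sum_i\mathbb E_A[\psi(u)\mathbf 1\{F(u)\le\pi_i\}].\tag{2}$$

If the calibration is empty, $\mathsf{Read}_j(G)$ is a single terminal state labeled with the first term. Otherwise it performs $m^{20}$ *tests* for each $i=1,\dots,J$ in turn. Put $\zeta=m^{-40}$. Suppose that the $\ell$th test overall belongs to $i$. It has two gates, all of whose slots have pool $A$:

- a *probe*, consisting of a single slot;
- a *reference*, given by Lemma 4.5 with $p=p_\ell=\pi_i-3\ell\zeta$.

A state records the test number and a running sum in $\mathbb R^b$. If the probe wins and holds $u$, we add $\psi(u)$ to the sum, with coordinates rounded to multiples of $m^{-10}$. If the reference wins, the sum is unchanged. The final label is the first term of (2) plus $m^{-20}$ times the sum.

There are $e^{O(b\log m)}=n^{o(1)}$ states, each with its own $m^{O(1)}$ slots. A path visits $m^{O(1)}$ of them. The pools have size at least $e^{-m^{0.9}}|S|\ge|S|/T$.

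**Property 2.** With empty calibrations there is nothing to prove, so consider the ladder. Each test on the run uses fresh slots, and $1/|A|<\zeta/3$. Apply Lemma 4.5, calling a slot open when the $F$-value of its point is at most $p_\ell\pm4\zeta/3$. Except with probability $2e^{-m^2}$, the $\ell$th reference attains its height at a point whose $F$-value is within $4\zeta/3$ of $p_\ell$. Assume that this holds for every test on the run.

Since $p_\ell-p_{\ell+1}\ge3\zeta$, the reference heights decrease during a sweep. Their $F$-values lie in $[m^{-2}/2,\,1-m^{-2}/2]$. As $A_j$ is concentrated, their squared heights are within $\gamma$ of $\operatorname{lev}(A_j)$. Consecutive levels differ by at least $3\gamma$, so the reference heights also decrease from one sweep to the next.

In each test, the winner is no higher than the reference and the loser is no lower. The combined run is therefore descending. Every loser is at least as high as $m^{-2}|A_j|/2\ge|S|/T$ points of $S$.

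Finally, a probe $u$ in a test for $i$ wins exactly when $F(u)\le\pi_i$, unless $F(u)$ is within $m^{-18}$ of $\pi_i$. The probes are independent and uniform in $A$. By Hoeffding's inequality, except with probability $e^{-\Omega(m^2)}$, at most an $m^{-7}$ fraction of the probes for each $i$ are exceptional, and every coordinate of every term in (2) is estimated within $O(m^{-6})$. The label is then within $O(\sqrt b\,Jm^{-6})\le m^{-3}$ of $Gq_j$.

The total failure probability is $e^{-\Omega(m^2)}\le n^{-3}$. All the families used above are explicit and have size $n^{o(1)}$, so the construction takes polynomial time. $\square$
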